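# On torus knots, Donaldson divisors and homotopy types of symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy types of closed simply connected symplectic manifolds up to one fixed direct factor, Schoen's Calabi–Yau threefold $Z$. For a finite simply connected complex $X$, the product $X\times Z$ is homotopy equivalent to a closed symplectic manifold if and only if $X$ satisfies the evident necessary conditions. The main tool is a symplectic surgery of degree one, built from torus knots, which removes double points of Lagrangian immersions.

## Introduction

The purpose of this paper is to find all homotopy-theoretic restrictions on closed simply connected symplectic manifolds that survive multiplication by a fixed manifold. Call a finite simply connected complex $X$ *formally symplectic* if

1. $X$ is a Poincaré complex of even dimension $2n$;
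2. its Spivak fibration comes from a complex vector bundle;
3. $a^n\ne0$ for some $a\in H^2(X;\mathbb Q)$.

Let $Z$ be Schoen's threefold [S], the fiber product of two generic rational elliptic surfaces. It is a simply connected projective manifold. Our main result, Theorem 7.1, says that

> *$X\times Z$ is homotopy equivalent to a closed symplectic manifold if and only if $X$ is formally symplectic.*

The question goes back to Thurston [Th], who conjectured that a closed almost complex manifold satisfying 3 is symplectic. This fails in dimension 4 and is open in higher dimensions. Its homotopy-theoretic versions were put forward in [LO, TO]. The evidence for them has come from examples which violate the properties of Kähler manifolds one at a time: McDuff [Mc] for Betti numbers, Gompf [Go] for fundamental groups, and Babenko–Taimanov [BT], Rudyak–Tralle [RT] and Fernández–Muñoz [FM] for formality. Theorem 7.1 treats at once all properties that pass to direct factors. Such a property, whether rational, modulo $p$ or integral, holds for all closed simply connected symplectic manifolds only if it follows from 1–3.

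The closest general results known to us are those of Eliashberg–Murphy [EM], which give symplectic forms with a singular point on certain connected sums, and of Fine–Panov [FP], which dominate any closed oriented even-dimensional manifold by a symplectic one. Neither produces a closed symplectic manifold of prescribed homotopy type. Some extra factor is necessary, cf. Milivojević [Mi1] and 7.4. We do not prove Thurston's conjecture itself, and we do not control the diffeomorphism type.

The proof runs as follows. We replace the normal discs of a Donaldson divisor by Milnor fibers of a torus knot. The new handles separate the sheets of a Lagrangian immersion (Section 4). This removes the singular points of [EM] and gives a symplectic manifold which differs from $X$ only in the middle homology (Section 5). The extra homology disappears in a bundle over a torus with suitable monodromy (Section 6). Finally, $Z$ is the union of two pieces, each a product with a torus. We change the direction of the monodromy between the pieces, so that each kills the fundamental group of the other (Section 7).

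Besides [EM], we rely on the theory of Donaldson [D1, D2], Auroux [A] and Mohsen [Mo]. Lemma 2.3 is a variant of a construction of Auroux–Gayet–Mohsen [AGM], and Lemma 2.4 is close to the Giroux–Mohsen construction of open books [Gi]. The surgery realizes symplectically a normal map of Petrie [P]. The use of fibered knots and mapping tori to preserve homology is modeled on Fintushel–Stern [FS] and Ionel–Parker [IP].

Homology has integer coefficients, and the circle is $\mathbb R/\mathbb Z$. A *divisor* is a closed symplectic submanifold of codimension 2 in the interior of a symplectic manifold. The letter $\Delta$ denotes a 2-disc.

## 1. Preliminaries on kernels and fibered hypersurfaces

**1.1. Recollection** ([B]). Given $f:N\to B$, we write $K_*(f)$ or $K_*(N)$ for the kernel of $f_*$ in homology. Let $N^{2m}$ be a closed manifold, $B$ a Poincaré complex and $\deg f=1$. Then $H_*(N)=K_*(f)\oplus f^!H_*(B)$, and the sum is orthogonal. If $K_j=0$ for $j<m$, then $K_j=0$ for $j>m$, and $K_m$ is free with unimodular intersection form.

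For any map of simply connected spaces with $f_*$ onto and $K_j=0$ for $j<m$, the Hurewicz theorem represents each class of $K_m$ by a sphere which is null-homotopic in the target.

**1.2. Lemma.** *Let $V\to T^j$ be a bundle with fiber $F$, and let $f:V\to B$ induce a surjection $H_*(F)\to H_*(B)$. Suppose that $K_*(F)$ has a finite $\mathbb Z^j$-invariant filtration such that, on each quotient, $\gamma-1$ is bijective for some $\gamma\in\mathbb Z^j$. Then $V\to B\times T^j$ is a homology equivalence.*

*Proof.* An element $\gamma$ acts trivially on the homology of $\mathbb Z^j$ with any coefficients. Hence $H_*(T^j;K_*(F))=0$. Now compare the Serre spectral sequences. ∎

**1.3. Definition.** Let $\xi$ be a stable complex vector bundle over $B$. A *$\xi$-structure* on a manifold $N$ is a map $f:N\to B$ with a stable isomorphism $TN\cong f^*\xi$. If $N$ is symplectic, the isomorphism is required to be complex.

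**1.4. Theorem** (Gromov, Lees; see [EMi]). *Let $\Lambda$ be $S^m$ or $D^m$, and let $\iota:\Lambda\to (N^{2m},\omega)$ be a map which is a Lagrangian immersion near $\partial\Lambda$, with $[\iota^*\omega]=0$ in $H^2(\Lambda,\partial\Lambda;\mathbb R)$. Let $\Phi:T\Lambda\otimes\mathbb C\to\iota^*TN$ be an isomorphism equal to $d\iota$ near $\partial\Lambda$. Then $(\iota,\Phi)$ is homotopic rel $\partial\Lambda$ to a Lagrangian immersion.* ∎

It suffices to give $\Phi$ stably, since $U(m)\to U$ is $2m$-connected. Our immersions will have only transverse double points.

**1.5. Recollection.** A closed hypersurface $Y$ in a symplectic manifold is *fibered* if it has a fibration $\theta:Y\to\mathbb R/\mathbb Z$ with symplectic fibers. The characteristic flow identifies $Y$ with a mapping torus
$$F_\varphi=(F\times\mathbb R)/\big((z,t+1)\sim(\varphi z,t)\big),$$
and $Y$ has a *collar* $Y\times(-\varepsilon,\varepsilon)$ with form $\omega_F+dr\wedge d\theta$. Suppose that $F$ is simply connected. We use three standard operations.

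(a) To *inflate* is to add a large non-negative 2-form pulled back from the $(r,\theta)$-annulus. By Thurston's argument [Th], this restores non-degeneracy after any compactly supported change of the closed form, or of a submanifold, which keeps the fibers symplectic.

(b) Any other presentation of the same bundle of symplectic manifolds as a mapping torus changes $\omega|_Y$ by $d(H\,d\theta)$, where $H$ is a function. We make it the characteristic presentation by cutting off $H$ in $r$ and inflating. Suppose that a neighborhood of $Y$ fibers over an annulus, and that a symplectomorphism $h$ preserves each fiber and commutes with the new transport. Then the new form and its collar can be taken $h$-invariant. Indeed, we can normalize $H$ by its fiberwise mean and construct the collar by parallel transport.

(c) Attaching a thin Weinstein handle along a Lagrangian sphere $v$ in a fiber gives a new fibered hypersurface. Its monodromy differs by the Dehn twist $\tau_v$; this is the local computation of [vK, §4]. If $v$ bounds an embedded Lagrangian disc on the side $r\ge0$, the handle can be found in any neighborhood of the disc. In homology, $\tau_vx=x\pm\langle x,v\rangle v$.

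## 2. Donaldson divisors in caps

**2.1. Definition.** For $m\ge2$, let $S_-$ be the contact sphere $S^{2m-1}$ given by the open book with page $T^*S^{m-1}$ and monodromy $\tau^{-1}$. It is overtwisted [CMP]. A *cap* is a compact connected symplectic $2m$-manifold whose boundary is concave and consists of copies of $S_-$. The boundary may be empty.

**2.2. Recollection.** Let $J$ be a compatible almost complex structure, and let $L$ be a Hermitian line bundle with curvature $-2\pi i\omega$. Sections $s_k$ of $L^k$ are measured in the metric of $(k\omega,J)$. They are *asymptotically holomorphic* if $s_k=O(1)$ in $C^3$ and $\bar\partial s_k=O(k^{-1/2})$ in $C^2$. They are *uniformly transverse* along a distribution if there is $\eta>0$ such that, wherever $|s_k|<\eta$, the restriction of $\nabla s_k$ to the distribution has a right inverse of norm at most $1/\eta$. For large $k$ we have the following facts.

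(a) Let $V$ be a compact domain or a closed hypersurface. An asymptotically holomorphic sequence has an arbitrarily $C^1$-small asymptotically holomorphic perturbation which is uniformly transverse along $TV\cap JTV$ ([D1, A]; for hypersurfaces, [Mo, §2.2]). By successive perturbations this holds for finitely many $V$ at once.

(b) On a closed manifold, a uniformly transverse asymptotically holomorphic section can be deformed, with its zero set fixed, to a member $s$ of a symplectic Lefschetz pencil $[s:s']$. This is the existence theorem of [D2] combined with the uniqueness theorem of [A].

**2.3. Lemma** (cf. [AGM]). *Let $\iota:\Lambda\to N$ be a Lagrangian immersion. Suppose that each double point has a Darboux chart in which $J$ is standard and the sheets are $\mathbb R^m$ and $i\mathbb R^m$. Suppose that $L$ has a parallel unit section $e$ over $\iota(\Lambda)$. Then there is an asymptotically holomorphic sequence $\sigma_k$ such that $\sigma_k/e^k$ is real and at least $1$ on any given compact part of $\iota(\Lambda)$.*

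*Proof.* Extend $\iota$ to a symplectic immersion of a thin disc cotangent bundle. Choose it linear near the double points, with fibers tangent to $JT\Lambda$. Extend $e$ by parallel transport along the fibers. The connection becomes $d-2\pi ik\lambda$, where $\lambda$ is the Liouville form.

Let $p$ be the fiber coordinate. The $(0,1)$-part of $d|p|^2+2i\lambda$ vanishes in the flat model, so it is $O(|p|^2)$ in general. Hence $\exp(-\pi k|p|^2)e^k$, cut off at a fixed distance, is asymptotically holomorphic. Let $\sigma_k$ be its sum over the sheets. Near a double point each sheet is a cotangent fiber of the other. So all contributions on $\iota(\Lambda)$ are non-negative multiples of $e^k$. ∎

After adding a piece of the symplectization, a cap has a collar $[\frac12,2]\times\partial N$ with $\omega=d(t\alpha)$. There we let $J$ preserve $\ker\alpha$ and take $\partial_t$ to the Reeb field. We trivialize $L$ so that $\nabla=d-2\pi it\alpha$. Put $e_k=\exp(-\pi k(t^2-1))$, cut off to zero between $t=\frac32$ and $t=2$.

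**2.4. Lemma.** *Let $s_k$ be asymptotically holomorphic, uniformly transverse on $N\setminus\{t<1\}$, and uniformly transverse along $\ker\alpha$ on $\{t=1\}$. Then, for large $k$, the zero set of $s_k+e_k$ is a divisor. Its tangent spaces are $O(k^{-1/2})$-close to complex subspaces.*

*Proof.* For $t\le\frac32$ the derivative
$$\nabla e_k=-2\pi kt\,(dt+i\alpha)\,e_k$$
is complex linear. So $\bar\partial(s_k+e_k)=O(k^{-1/2})$, and it suffices to show that the derivative is uniformly surjective at the zeros.

For $t\le1-k^{-3/4}$ the term $e_k$ is exponentially large, and there are no zeros. Outside $\{t< 1+k^{-3/4}\}$ it is exponentially small in $C^1$. The remaining layer has width $O(k^{-1/4})$ in our metric. There $s_k$ is still transverse along $\ker\alpha$, with constant $\eta/2$.

At a zero in this layer we have $|e_k|=|s_k|$. If this number is less than $\eta/2$, we restrict to $\ker\alpha$, where $\nabla e_k$ vanishes. Otherwise $\nabla e_k$ has norm of order $\sqrt k$ and dominates $\nabla s_k$. ∎

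## 3. Torus knot surgery

**3.1. Construction.** Let $D\subset N^{2m}$ be a divisor with normal bundle $\nu$, and let $q\ge3$ be odd. Let $s$ be a section of $\nu^{2q}$ which cuts out a divisor $S\subset D$ transversally, with the symplectic coorientation. We assume that $S$ meets every component of $D$.

Choose a unitary connection $\alpha$ on $\nu$. A neighborhood of $D$, called the *tube*, is a disc bundle $\{\mu\le2\mu_0\}$ with form $\omega_D+d(\mu\alpha)$. Here $\mu$ is the moment map of the circle action and $\mu_0$ is small.

Give $\nu^q\oplus\nu^2$, with fiber coordinates $(x,y)$, the analogous coupling form, with moment map $\mu=\pi(q|x|^2+2|y|^2)$. Rescale the map $u\mapsto(u^q,u^2)$ radially so that it preserves $\mu$. It then identifies the punctured tube symplectically with the punctured hypersurface $x^2=y^q$. Put
$$R=\{x^2-y^q=\delta\,\beta(\mu)\,s,\ \ \mu\le2\mu_0\},$$
where $\delta>0$ is small, $\beta=1$ for $\mu\le\mu_0/2$, and $\beta=0$ for $\mu\ge\mu_0$. The *knot surgery* $N'$ is obtained from $N$ by replacing the tube with $R$.

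The fiber of $R\to D$ is contractible over $S$. Elsewhere it is the Milnor fiber $\Sigma$ of the $(2,q)$ torus knot.

The equivariant function $x\bar y^{(q-1)/2}$, rescaled radially, maps $R$ to the tube and extends by the identity to a map $c:N'\to N$ of degree one.

Let $h^t$ be the flow of a function of $\mu$ whose derivative is $1/2q$ for $\mu\le\mu_0$ and $0$ near $2\mu_0$. It takes the surgery defined by $s$ to that defined by $e^{2\pi it}s$. Thus $h=h^1$ acts on $N'$, and $ch\simeq c$.

**3.2. Proposition.** *For small $\delta$ the following holds.*

(i) *$N'$ is symplectic, $[\omega']=c^*[\omega]$, and $h$ is a symplectomorphism.*

(ii) *The map $c$ induces an isomorphism of fundamental groups. This remains true after deleting a codimension 2 submanifold which is transverse to $S$ and meets the tube in a union of fibers.*

(iii) *The map $h-1$ is bijective on $K_*(c)$ and zero on $c^!H_*(N)$.*

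(iv) *Let $\mathcal O$ be a line bundle with a section $t$ cutting out $D$. Then $N'$ is the transverse zero set of a bounded perturbation of Petrie's fiberwise proper map of degree one*
$$\Pi:\mathcal O^q\oplus\mathcal O^2\to\mathcal O^{2q}\oplus\mathcal O,\qquad \Pi(x,y)=\big(x^2-y^q,\ x\bar y^{(q-1)/2}\big).$$
*The resulting stable isomorphism*
$$TN'\cong c^*(TN+\zeta),\qquad \zeta=\mathcal O^q+\mathcal O^2-\mathcal O^{2q}-\mathcal O,$$
*is homotopic to a complex one.*

*Proof.* (i) For $\mu\ge\mu_0/2$ the hypersurface $R$ is $C^1$-close to $x^2=y^q$, and so it is symplectic.

The kernel of a complex-valued covector $\gamma$ is symplectic if the Poisson bracket $\{\gamma\}$ of its real and imaginary parts is positive. The coupling form splits into vertical and horizontal parts. So for $\mu\le\mu_0/2$ we need
$$|d(x^2-y^q)|^2+\delta^2\{\nabla s\}>0.\tag{$*$}$$
Near $S$ the second term is positive. Elsewhere $|x^2-y^q|\ge\mathrm{const}\cdot\delta$. So the first term is at least $\mathrm{const}\cdot\delta^{2-2/q}$, and it dominates.

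Both $\omega'$ and $c^*\omega$ differ from $\omega_D$ by differentials of 1-forms equal to $\mu\alpha$ near $\partial R$. Hence they are cohomologous. The map $h$ is the restriction of an ambient symplectomorphism.

(ii) The preimage in $R$ of a small normal disc to $S$ is contractible. So $\pi_1\Sigma$ and a lift of each meridian of $S$ die in $R$. Hence $R\to D$ is an isomorphism on $\pi_1$ for each component, and van Kampen's theorem applies. The deletion does not affect this argument.

(iii) For $U\subset D$, let $\mathcal K_j(U)$ be the $(j+1)$-st relative homology group of the map $R|_U\to U$. By excision, $K_*(c)=\mathcal K_*(D)$. The reduced homology of a fiber is $0$ or $H_1(\Sigma)$. On the latter, $h$ has characteristic polynomial $(t^q+1)/(t+1)$, which equals $1$ at $t=1$. By the Mayer–Vietoris sequence, $h-1$ is bijective on $\mathcal K_*(D)$. The second claim follows from $ch\simeq c$.

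(iv) The equations are $x^2-y^q=\delta\beta s$ and $x\bar y^{(q-1)/2}=t$. Over the tube, the second one eliminates the normal coordinate $t$, and the first one is the equation of the symplectic hypersurface $R$. Where $\beta=0$, they have a unique solution $(x,y)$. In the frame $t/|t|$, the derivative of $\Pi$ at this solution is an orientation preserving isomorphism depending only on $|t|$.

So the stable isomorphism can be made complex on each of the two regions. On their overlap both homotopies are circle invariant. Hence they differ by a single loop in $SO/U$, and this space is simply connected. ∎

Suppose now that $[s:s']$ is a symplectic Lefschetz pencil on $D$. Over a large disc $\Delta\subset\mathbb C$ consider the sections $us+s'$. Near $\partial\Delta$, cut off $s'$ and rescale, so that they become $(u/|u|)s$. If $\Delta$ has large area, their zero set in $D\times\Delta$ is a divisor: it has symplectic fibers, and near a node it is a holomorphic graph. Let $E_h\to\Delta$ be the corresponding knot surgery of $N\times\Delta$.

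**3.3. Proposition.** *For a suitable connection and small $\delta$, there are Lagrangian spheres $v_1,\dots,v_l\subset N'$ bounding Lagrangian discs in $E_h$, such that $h=\tau_{v_1}\cdots\tau_{v_l}$ in homology. The space $E_h$ retracts onto the union of $N'$ and these discs. The $v_i$ generate $K_*(c)$, which is therefore concentrated in degree $m$.*

*Proof.* Take the connection flat near the critical points of the pencil. Multiply the section by a nowhere zero function, so that near each node it equals $u-u_0-\sum z_i^2$. By $(*)$, the fibers of $E_h$ are symplectic away from the isolated critical points of
$$u=u_0+\textstyle\sum z_i^2+\delta^{-1}(x^2-y^q).$$
Near these points the form tames the complex structure.

A small linear perturbation, cut off, turns $E_h$ into a Lefschetz fibration with symplectic fibers. Its thimbles are Lagrangian discs, as in [Se]: they are stable manifolds of the Hamiltonian field of $\operatorname{Im}u$, which is hyperbolic by taming. The boundary monodromy is isotopic to $h$, so the formula is that of Picard–Lefschetz.

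The $v_i$ die in $N\times\Delta$, so they lie in $K_*(c)$. Their span contains the image of $h-1$, which is $K_*(c)$. ∎

## 4. Removal of double points

**4.1. Theorem.** *Let $N^{2m}$ be a cap with $[\omega]=c_1(L)$. Let $\iota:\Lambda\to N$ be a Lagrangian immersion of a finite union of spheres and discs, which near $\partial\Lambda$ is a cylinder over a Legendrian link in $\partial N$. Then there are*

- *a knot surgery $c:N'\to N$ with $\mathcal O=L^k$ and with $K_*(c)$ concentrated in degree $m$, and*
- *a Lagrangian embedding $\iota':\Lambda\to N'$ such that $(c\iota',d\iota')$ is homotopic to $(\iota,d\iota)$ rel $\partial\Lambda$.*

The differentials are compared stably by 3.2(iv), where $\zeta$ is trivialized off $D$ by $t$.

*Proof.* *Step 1. Preparation.* The flat bundle $\iota^*L$ has a parallel unit section $e$, equal to $1$ near $\partial\Lambda$. At a double point, replace one sheet by the graph of the differential of a small function which is constant near that point. This multiplies the ratio of the two values of $e$ by any phase close to $1$. So we may assume that all these ratios are roots of unity. After passing to a power of $L$, the section $e$ descends to $\iota(\Lambda)$.

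At each double point choose a Darboux chart with sheets $\mathbb R^m$ and $i\mathbb R^m$. Take a small $(m-1)$-sphere $\ell_1\subset\mathbb R^m$ which coincides with $\mathbb R^{m-1}\times0$ near the origin. Put $\ell_2=i\ell_1$ and $\Theta=\ell_1\cup\ell_2$.

The cotangent lifts of collars of the $\ell_j$ identify a neighborhood of $\Theta$ with $U\times\{|w|<\varepsilon\}$, where $U$ is a plumbing of disc cotangent bundles of $\ell_1$ and $\ell_2$. The sheets become $\ell_1\times\mathbb R$ and $\ell_2\times i\mathbb R$. Take $J$ to be a product there. Trivialize $L$ so that $e=1$ and the connection is a product, radial in $w$.

*Step 2. The divisor $D$.* Apply 2.3 to $\iota$ and to $\Theta\subset U$, obtaining $\sigma_k$ and $\sigma_k^\Theta$. Put $\tilde w=\sqrt k\,w$. For a large constant $\kappa$, consider the asymptotically holomorphic sequence
$$\sigma_k+\kappa\,\sigma_k^\Theta\cdot\big(1-(1-i)\tilde w\big)\,e^{-\pi|\tilde w|^2/2},$$
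with one such cut-off term for each double point. Perturb it slightly by 2.2(a) and add $e_k$. By 2.4 the zero set is a divisor $D$.

For $\tilde w\in\mathbb R\cup i\mathbb R$, the number $1-(1-i)\tilde w$ lies in the sector $|\arg|\le3\pi/4$. On $\iota(\Lambda)$, the term $\sigma_k+e_k$ is real and at least $1$. So the unperturbed sum has modulus at least $1/\sqrt2$ there, and $D$ misses $\iota(\Lambda)$.

For a small fixed $\rho$, we have $|\sigma_k^\Theta|\ge\frac12$ on the $\rho k^{-1/2}$-neighborhood of $\Theta$ in $U$. Over this neighborhood, and for $|\tilde w|\le1$, the equation of $D$ is
$$1-(1-i)\tilde w=O(1/\kappa),$$
with the error measured in $C^1$. Cut off the error near $\Theta$. The divisor stays symplectic and disjoint from $\iota(\Lambda)$. It now meets $U'\times\{|\tilde w|\le1\}$ exactly in $U'\times\{(1+i)/2\}$, where $U'$ is a smaller neighborhood of $\Theta$.

*Step 3. The divisor $S$.* We have $\nu=L^k|_D$. Apply 2.3 and 2.2(a) to the union of the $\Theta$'s in $D$. For large odd $q$ we get a uniformly transverse section $s$ of $\nu^{2q}$ whose argument on each $\Theta$ is nearly constant. By 2.2(b) we may assume that it belongs to a pencil, so 3.3 applies. Multiplying by a nowhere zero function, we make $s=1$ near each $\Theta$.

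Choose the tube to miss $\iota(\Lambda)$ and to be a product near each $\Theta$. Perform the surgery.

*Step 4. The embedding.* After shrinking $U'$, the set $U'\times\{|\tilde w|\le1\}$ has become a symplectic product $U'\times\Sigma'$, where $\Sigma'$ is a disc with $(q-1)/2$ handles. In $\Sigma'$ the ends of the real and of the imaginary diameter can be joined by disjoint embedded arcs $\gamma_1$ and $\gamma_2$. Replace the two sheets by $\ell_1\times\gamma_1$ and $\ell_2\times\gamma_2$. This defines a Lagrangian embedding $\iota'$.

The paths $c\gamma_j$ are homotopic to the diameters, and so $c\iota'\simeq\iota$. The differentials then differ by a map from $\Lambda$ to the stable unitary group. This map is supported on the collars of the $\ell_j$ and depends only on the collar parameter. Since $\ell_j$ bounds a disc in $\Lambda$, it is null-homotopic rel $\partial\Lambda$. ∎

We also need a version adapted to a fibered hypersurface $Y\subset N$ with simply connected fiber $G$. By *thimbles* we mean disjoint embedded Lagrangian discs which meet the collar in sets $v\times\{\theta\}\times[0,\varepsilon)$.

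**4.2. Proposition.** *Suppose that $\iota(\Lambda)$ misses $Y$ and a given finite set of thimbles. After operations 1.5(a),(b), Theorem 4.1 holds with the following additions.*

(i) *The tube misses the thimbles.*

(ii) *A thin collar of $Y$ projects to an annulus $A$, and this projection is constant on the fibers of the tube.*

(iii) *Over a disc $\Delta\subset A$, the manifold $N$, the divisor $D$ and the tube are products. The disc $\Delta$ contains $2q$ small discs, over each of which $N'$ is the fibration $E_h$ of a knot surgery of $G$. Over the rest of $\Delta$, the section $s$ varies only by a phase.*

(iv) *Outside the small discs, the fibers of $N'$ over $A$ are symplectic.*

*Proof.* Choose $J$ to preserve the tangent spaces of the fibers of $Y$. Include the thimbles, slightly prolonged, in the definition of $\sigma_k$, and include $Y$ in 2.2(a). Then $D$ misses the thimbles, and near $Y$ it has symplectic fibers.

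Let $\sigma$ be the pull-back of a 2-form of total mass $1$ on the annulus, supported away from $r=0$. For large $k$, the form $k\omega-\sigma$ is symplectic on $D$. It has a compatible almost complex structure which is tamed by $\omega$ and preserves the fibers of $Y\cap D$. Its class is $c_1(\nu_0)$, where $\nu_0=\nu\otimes\mathcal O(-G)$.

Carry out Step 3 for this form, including $Y\cap D$ in 2.2(a). We get a section $s_0$ of $\nu_0^{2q}$ whose zero set $S_0$ is a divisor for $\omega$, with symplectic fibers near $Y$. Fix a fiber $G$ away from the thimbles, and put $D_G=D\cap G$. Then 2.2(b) applies both to $s_0$ and to its restriction $s_G$ to $D_G$.

Reparametrize the family of fibers of $(D,S_0)$ so that it is independent of $r$ near $Y$ and constant over a small disc $\Delta$ around the point under $G$. Inflate.

Along $Y$ choose standard tubes in the fibers, constant over $\Delta$. On their union the model form $\omega_D+d(\mu\alpha)$ agrees with $\omega$ on $D$ and on the fibers of $Y$. So the difference is $d(H\,d\theta)$ with $H|_D=0$. Cut off $H$, add this term and inflate. The relative neighborhood theorem extends the tube over all of $D$. This gives (i) and (ii).

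Identify $\nu$ with $\nu_0$ outside $\Delta$. In the product trivialization of $\nu$, the section $s_0$ over $\partial\Delta$ is $s_G$ times a phase of degree $2q$. Extend it over $\Delta$ by inserting $2q$ copies of the family used to define $E_h$, and inflate. This defines $s$ and gives (iii). The estimate $(*)$, applied fiberwise, gives (iv).

It remains to check that $\mathcal K_j(D)=0$ for $j<m$, in the notation of the proof of 3.2(iii). Write $D=D^\circ\cup(D_G\times\Delta)$. By 3.3, $\mathcal K_*(D_G)$ is concentrated in degree $m-1$.

For the data $(\nu_0,s_0)$, the group $\mathcal K_j(D)$ vanishes for $j<m$, again by 3.3. The relative group $\mathcal K_j(D,D^\circ)=\mathcal K_{j-2}(D_G)$ vanishes for $j\le m$. Hence $\mathcal K_j(D^\circ)=0$ for $j<m$, and this group is the same for $(\nu,s)$.

For $(\nu,s)$, Proposition 3.3 gives $\mathcal K_j(D_G\times\Delta)=0$ for $j<m$. Also $\mathcal K_j(D_G\times\partial\Delta)=0$ for $j<m-1$. The Mayer–Vietoris sequence and 1.1 finish the proof. ∎

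**4.3. Lemma.** *In 4.1 or 4.2, let $N$ be closed, and let $f:N\to B$ have degree one, with $K_*(f)$ concentrated in degree $m$. Suppose that the components of $\Lambda$ represent a basis of $K_m(f)$. Let $\tau$ be the product of the Dehn twists along the components of $\iota'(\Lambda)$. Then $\tau h-1$ is bijective on $K_*(fc)$.*

*Proof.* We have $K_*(fc)=K_*(f)\oplus K_*(c)$. By 3.2(iii), only degree $m$ needs attention. The new spheres have classes $(b_i,b_i')$, where $\{b_i\}$ is the given basis. Since they are disjoint,
$$(\tau h-1)(x,x')=\Big(\sum\lambda_ib_i,\ (h-1)x'+\sum\lambda_ib_i'\Big),\qquad \pm\lambda_i=\langle x,b_i\rangle+\langle hx',b_i'\rangle .$$
A prescribed value of the left-hand side determines the $\lambda_i$. It then determines $x'$, because $h-1$ is bijective. Finally it determines $x$, because the form on $K_m(f)$ is unimodular. Each of these equations has a solution. ∎

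## 5. Applications to maps of degree one

**5.1. Recollection.** Legendrian surgery on the zero sections of two pages of $S_-$ gives the open book with monodromy $\tau$, which is the standard contact sphere [vK]. Let $C$ be the corresponding Weinstein cobordism.

The sphere $S_-$ bounds a ball $B_-$, a neighborhood of a negative Lefschetz critical point. The union $B_-\cup C$ is a domain in the hypersurface $\sum z_i^2=P(u)$ of $\mathbb C^m\times\Delta$, where the smooth function $P$ has three zeros, of signs $-,+,+$. So it has a stable framing, compatible with the symplectic structure of $C$. A homotopy from $P(u)$ to $u$ gives a framed bordism rel boundary from $B_-\cup C$ to the standard ball.

For a cap $N$, let $\widehat N$ be its union with copies of $B_-$. A $\xi$-structure on $\widehat N$ is required to be complex for the symplectic structure on $N$ and for this framing on $B_-$.

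**5.2. Proposition.** *Let $N^{2m}$ be a cap, and let $f:\widehat N\to B$ carry a $\xi$-structure, with $[\omega]=f^*c_1(L)$. Then there are a knot surgery $N'$, as in 4.1 or 4.2, and a closed symplectic manifold $N''$ obtained from $\widehat{N'}$ by replacing copies of $B_-\cup C$ with balls. After a homotopy, $fc$ is constant on these copies. The manifold $N''$ has a $(\xi+\zeta)$-structure bordant to that of $\widehat{N'}$.*

In particular, $N''$ and $\widehat N$ have the same fundamental group, the same homology outside degree $m$, and the same image in $H_*(B)$.

*Proof.* We may assume that near each $B_-$ the map $f$ is constant and the structure is the framing of 5.1. The two attaching spheres of $C$ bound discs in a collar of $S_-$. Cover these by isomorphisms $\Phi$ which, in terms of the framings, coincide with the differentials of the cores of $C$. By 1.4 and 4.1, they become disjoint embedded Lagrangian discs in $N'$.

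A neighborhood of the union of $S_-$ and these discs is a copy of $C$. Its convex boundary is the standard contact sphere, so we can replace it by a star-shaped domain in $\mathbb C^m$.

By the last assertion of 4.1, the structure on this copy of $C$ is homotopic to the standard framing along the cores, and hence everywhere. The bordism of 5.1 completes the proof. ∎

From now on $X$ is formally symplectic of dimension $2n\ge4$, and it is oriented so that $a^n>0$.

**5.3. Theorem.** *There is a closed symplectic manifold $M$ with an $n$-connected map $f:M\to X$ of degree one and with $[\omega]=f^*a$. The map carries a $\xi$-structure for some $\xi$.*

*Proof.* Let $\Omega_j(\xi)$ be the bordism group of $j$-manifolds with $\xi$-structure over $X$. By condition 2 and transversality, some $\Omega_{2n}(\xi_0)$ contains a class of degree one. Replace $a$ by a large multiple, so that $a=c_1(L)$ and
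$$\big(c_1(\xi_0)-(n-1)a\big)\,a^{n-1}<0.$$

Taking zero sets of sections of $L$ defines a homomorphism $\Omega_j(\xi)\to\Omega_{j-2}(\xi-L)$. Call a class in $\Omega_{2m}(\xi)$ *admissible* if it arises from a class of degree one by applying this operation $n-m$ times. Taking zero sets of Petrie's map $\Pi$, for $\mathcal O=L^k$, commutes with this operation and preserves degree. So, by 3.2(iv), knot surgery preserves admissibility.

We construct, for $m=1,\dots,n$, a closed symplectic manifold $M_m$ representing an admissible class in some $\Omega_{2m}(\xi)$, with $f$ $m$-connected and $[\omega]=f^*a$. Then $M=M_n$.

*The case $m=1$.* The admissible class coming from $\xi_0$ has negative even Chern number $c_1$. Since $X$ is simply connected, surgery gives a connected representative of genus at most $1$. Add trivial handles until the Euler characteristic equals $c_1$, and choose an area form.

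*The inductive step.* Let $\widetilde X\to X$ and $P\to M_{m-1}$ be the circle bundles of $L$. The manifold $M_{m-1}$ is bordant to the zero set of a section of $L$ on an admissible $2m$-manifold. Glue the circle bundle over the bordism to the complement of this zero set. We get a manifold $W\to\widetilde X$ with boundary $P$ such that
$$\widehat N=(\text{disc bundle over }M_{m-1})\cup_PW$$
is admissible.

By surgery in the interior, make $W\to\widetilde X$ $m$-connected [W2, Theorem 1.2]. The homotopy fiber of $M_{m-1}\cup_P\widetilde X\to X$ is the join of $S^1$ with that of $M_{m-1}\to X$, so it is $m$-connected. Hence $\widehat N\to X$ is $m$-connected.

The disc bundle is symplectic, with concave contact boundary $P$. The theorem of Eliashberg–Murphy [EM, Theorem 1.1] concerns a connected almost symplectic cobordism between non-empty contact manifolds. It says that the cobordism is homotopic rel boundary to a Liouville cobordism if the negative end is overtwisted. In dimension 4 the positive end must be overtwisted too. So, if $m=2$, we first insert at $P$ the cobordism from $P\#S_-$ to $P$ given by $C$. This adds only a simply connected, framed null-bordant summand.

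The only obstruction to destabilizing the stable complex structure of $W$ rel boundary is the integer $o(W)=\frac12(c_m-\chi)$ [T]. Here $c_m$ is taken relative to the normal field along the boundary, and $o$ is additive under gluing. We have $o(C)=0$, and the bordism of 5.1 then gives $o(B_-)=-(-1)^m$. Connected sum with $S^m\times S^m$ changes $o(W)$ by the same amount. So we can arrange that $o(W)=j\cdot o(B_-)$ with $j\ge1$.

Removing $j$ balls from $W$ now leaves an almost symplectic cobordism whose negative end consists of $j$ copies of $S_-$. Make it Liouville by [EM], scale it down, and glue it to the disc bundle. The result is a cap $N$. Its symplectic class is dual to $M_{m-1}$ and so equals $f^*a$. By 5.2 and 3.2(i), the manifold $M_m=N''$ has the required properties. ∎

## 6. Applications to monodromy

If a manifold contains a fibered hypersurface with simply connected fiber, we denote by $p$ the Pontryagin–Thom map to $S^2$ defined by a fiber. If the hypersurface separates, we take $p$ to be the projection onto an annulus on the collar, and to map the two sides into the two complementary discs. We scale $a$ to be integral.

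**6.1. Proposition.** *There is a closed symplectic manifold $N^{2n+2}=E_+\cup_YE_-$, where $Y=G_\varphi$ is a fibered hypersurface, with a map $f:N\to X$ such that:*

(i) *$G$, $E_+$ and $E_-$ are simply connected;*

(ii) *$f|_G$ has degree one, $[\omega|_G]=f^*a$, and $\varphi-1$ is bijective on $K_*(G)$;*

(iii) *$(f,p):N\to X\times S^2$ carries a $\xi$-structure, and its kernel is concentrated in degree $n+1$.*

*Proof.* *Step 1. A good product of twists.* Take $M$ from 5.3. Represent a basis of $K_n(M)$ by spheres which are null-homotopic in $X$. The null-homotopies trivialize $TM$ stably along the spheres. Use these trivializations, and the stable framing of $S^n=\partial D^{n+1}$, as $\Phi$ in 1.4.

By 4.1 the spheres become embedded in a knot surgery $M'$. Add to them the vanishing cycles of 3.3. By 4.3 we get Lagrangian spheres $v_1,\dots,v_l\subset M'$ such that $\varphi_0-1$ is bijective on $K_*(M')=K_n(M')$, where $\varphi_0=\tau_{v_1}\cdots\tau_{v_l}$. In particular, the $v_i$ generate $K_n(M')$.

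Attach handles to $M'\times\Delta$ along the $v_i$. This gives a Lefschetz fibration $E$ with boundary $M'_{\varphi_0}$. The structure of $M'$ over $X$ extends over every handle. For the first spheres this follows from the choice of $\Phi$ and from 4.1. For the vanishing cycles it follows from 3.2(iv), applied to $E_h$. The kernel of $E\to X$ is concentrated in degree $n+1$.

*Step 2. A cap.* Glue to $E$ the flat $M'$-bundle over a disc with $l$ holes, with monodromy $\tau_{v_i}^{-1}$ around the $i$-th hole. Let $U_i$ be a disc cotangent bundle of $v_i$ which supports $\tau_{v_i}$. Over the $i$-th hole glue in $(M'\setminus U_i)\times\Delta$, where $\Delta$ has large area. The remaining boundary consists of the mapping torus of $\tau_{v_i}^{-1}|_{U_i}$ and of $\partial U_i\times\Delta$. After rounding corners it is the contact open book $S_-$, and it is concave. So we have a cap $N_0$.

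The manifold $\widehat N_0$ is the double of $E$. On both halves the stable complex tangent bundle is the bundle along the fibers, so the folding map gives a $\xi$-structure. By 1.2, $\partial E\to X\times S^1$ is a homology equivalence. Hence the kernel of $\widehat N_0\to X\times S^2$ is $K_*(E)\oplus K_*(E)$. The complement of a fiber is simply connected. After inflating, $[\omega]$ comes from an integral class on $X\times S^2$.

*Step 3. Closing the cap.* Apply 5.2 to $N_0\to X\times S^2$. In doing so, use 4.2 for the hypersurface $M'\times\partial\Delta$ inside $E$, with the cores of the handles as thimbles. Call the resulting closed manifold $N$ and its fiber $G$. Then (iii) holds. By 3.2(ii), both $G$ and $N\setminus G$ are simply connected.

Choose a disc in $A$ which contains exactly one of the small discs, and whose boundary carries the feet of the thimbles in their cyclic order. Let $E_+$ be the part of $N$ over this disc, together with thin handles around the thimbles, see 1.5(c).

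We have $K_*(G)=K_*(M')\oplus K_*(G\to M')$. The $v_i$ miss the tube, so they are orthogonal to the second summand. Hence the monodromy $\varphi$ of $\partial E_+$ acts as $\varphi_0\oplus h$, which proves (ii).

Finally, $E_+$ is obtained from $G\times\Delta$ by attaching handles of index and coindex $n+1\ge3$. So $E_+$ is simply connected, and $\pi_1E_-=\pi_1(N\setminus G)=1$. ∎

**6.2. Proposition.** *There are a closed simply connected symplectic manifold $F^{2n}$, commuting symplectomorphisms $\psi,h$ of $F$, and a continuous family of degree one maps $f_t:F\to X$, $t\in\mathbb R$, with*
$$f_{t+1}=f_t\psi,\qquad f_th=f_t,\qquad f_t^*a=[\omega].$$
*Furthermore, for $\psi_1=\psi$ and $\psi_2=\psi h$, the mapping torus $F_{\psi_j}$ is a separating fibered hypersurface in a closed symplectic manifold $W_j$. There are a symplectomorphism $g$ of $W_j$ and a map $f:W_j\to X$ such that:*

(i) *$h-1$ is bijective on an invariant subgroup of $K_*(F)$, and $\psi-1$ is bijective on the quotient;*

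(ii) *on the collar, $g$ is fiberwise $h$ and $f$ is given by the $f_t$, and $fg\simeq f$ rel the collar;*

(iii) *$g-1$ is bijective on the kernel of $(f,p):W_j\to X\times S^2$;*

(iv) *the complement of a fiber in $W_j$ is simply connected.*

*Proof.* Take $N$ from 6.1, inflated so that $[\omega]$ is integral. By 1.2 and the Mayer–Vietoris sequence,
$$K_*(N)=K_*(E_+\to X)\oplus K_*(E_-\to X).$$
So, by 1.1, $K_{n+1}(N)$ has a basis of spheres which miss $Y$ and are null-homotopic in $X\times S^2$. By 6.1(iii) and 1.4, we may take them to be Lagrangian immersions.

Apply 4.2. Let $W$ be the resulting knot surgery and $F$ its fiber, and put $g=\tau h$. Then (iii) is 4.3, and (iv) follows from 3.2(ii).

Choose two essential embedded circles in $A$ which avoid the small discs, agree outside $\Delta$, and pass on opposite sides of exactly one small disc. Identify the fibers along them by parallel transport outside $\Delta$, and by the maps $h^t$ of 3.1 inside $\Delta$. These identifications commute with $h$. After reversing both circles if necessary, the two monodromies are $\psi$ and $\psi h$.

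Let $W_j$ be $W$ with its form modified by 1.5(b), $h$-invariantly, near the $j$-th hypersurface. The map $c$ is fiberwise there, so $\psi$ induces $\varphi^{\pm1}$ on $K_*(G)$. Thus (i) holds with the subgroup $K_*(F\to G)$.

Deform $f:N\to X$ so that it factors through $G$ on $G\times\Delta$ and is constant on the fibers of the tube. Compose it with $c$. The new map $f$ is $h$-invariant and is unchanged by the identifications over $\Delta$. So it defines the same family $f_t$ on both hypersurfaces, and we may make it independent of $r$ on the collars.

Finally, $f$ is null-homotopic on the support of $\tau$, which misses the collars. Hence $f\tau\simeq f$, and so $fg\simeq f$, rel the collars. ∎

## 7. Homotopy types of symplectic manifolds

Let $E(1)$ be a rational elliptic surface, and let $E(1)^\circ$ be the complement of a neighborhood of a regular fiber. The manifold $E(1)^\circ$ is simply connected. Place the singular values of the two factors of the fiber product $Z$ in opposite hemispheres. This gives
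$$Z=\big(T^2\times E(1)^\circ\big)\cup_{T^4\times S^1}\big(E(1)^\circ\times T^2\big),$$
see [Gr, §4].

**7.1. Theorem.** *For a finite simply connected complex $X$ the following are equivalent:*

(i) *$X$ is formally symplectic;*

(ii) *$X\times Z$ is homotopy equivalent to a closed symplectic manifold;*

(iii) *$X\times X'$ is homotopy equivalent to a closed symplectic manifold for some finite connected complex $X'$.*

*In (ii), the symplectic class can be chosen to restrict to any given $a\in H^2(X;\mathbb Q)$ with $a^n\ne0$.*

*Proof.* Clearly (ii) implies (iii). Assume (iii). Then both factors are Poincaré complexes [W1]. The Spivak fibration of $X$ is the restriction of that of the product, so it is complex. The symplectic class is a sum $a+a'$ of classes on the factors. Its top power is non-zero, which forces $\dim X=2n$ and $a^n\neq0$. So (i) holds.

Assume (i). If $n\le1$, then $X$ is homotopy equivalent to a point or to $S^2$, and (ii) is clear. Let $n\ge2$, and take the data of 6.2.

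*The divisors.* Give $T^4$ coordinates $x_1,x_2,y_1,y_2$ and the form $dx_1\wedge dx_2+dy_1\wedge dy_2$. For integral linear forms $\chi$ and $\epsilon$, define the symplectic manifold
$$F(\chi,\epsilon)=(F\times\mathbb R^4)\big/\big((z,v+e)\sim(\psi^{\chi(e)}h^{\epsilon(e)}z,\,v),\ e\in\mathbb Z^4\big).$$
It has a *canonical map* to $X$, given by $(z,v)\mapsto f_{\chi(v)}(z)$. If $(\chi,\epsilon):\mathbb Z^4\to\mathbb Z^2$ is onto, then $F(\chi,\epsilon)\to X\times T^4$ is a homology equivalence, by 6.2(i) and 1.2. This applies to
$$D_1=F(x_1,\,x_2),\qquad D_2=F(x_2-y_2,\,x_2),\qquad D_3=F(y_1,\,y_1+y_2).$$

*The end pieces.* We have $D_1=Q_0\times T^2_y$, where $Q_0$ is an $F$-bundle over $T^2_x$. Put $V_0=Q_0\times E(1)$ and $Z_0=T^2_x\times E(1)$, and identify $T^2_y$ with a fiber of $E(1)$. Then $D_1$ is a divisor in $V_0$, and the canonical map gives a homology equivalence $V_0\to X\times Z_0$.

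In the same way, $D_3=T^2_x\times Q_3$ is a divisor in $V_3=E(1)\times Q_3$, and we put $Z_3=E(1)\times T^2_y$.

*The middle pieces.* Put $\epsilon_1=x_2$ and $\epsilon_2=y_2$. For $j=1,2$, let $V_j$ be the flat $W_j$-bundle over $T^4$ with monodromy $g^{\epsilon_j}$, and let $Z_j=S^2\times T^4$. By 6.2(ii), $f$ extends to $V_j$. So does $p$, since it maps the two sides of the collar into discs. By 6.2(iii) and 1.2, the map $V_j\to X\times Z_j$ is a homology equivalence.

For a constant $r_0$, the equations $r=r_0$, $\theta=\chi(v)$ define a symplectic 4-torus in $(\text{annulus})\times T^4\subset Z_j$ with trivial normal bundle. Its preimage is $F(\chi,x_2)$ in $V_1$, and it is $F(\chi,\chi+y_2)$ in $V_2$. On these preimages $f$ is the canonical map. Using two values of $r_0$, we find disjoint divisors
$$D_1,D_2\subset V_1\quad(\chi=x_1,\ x_2-y_2),\qquad D_2,D_3\subset V_2\quad(\chi=x_2-y_2,\ y_1).$$

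The complement of neighborhoods of the two tori in $Z_j$ is an annulus bundle over $T^4$ with zero Euler class. We trivialize it and frame the tori accordingly.

*The sum.* Form the symplectic sum [Go]
$$V=V_0\,\#_{D_1}\,V_1\,\#_{D_2}\,V_2\,\#_{D_3}\,V_3,$$
with framings pulled back from the $Z_i$. The corresponding sum of the $Z_i$ is $Z$, because the middle pieces contribute only collars. The maps to $X$ agree on the divisors. So, after a homotopy near the divisors, we obtain a map $V\to X\times Z$.

The maps $V_i\to X\times Z_i$ and $D_i\to X\times T^4$ are homology equivalences. By the Thom isomorphism and the five lemma, so are the maps between the complements of the divisors. By the Mayer–Vietoris sequence, so is $V\to X\times Z$.

*The fundamental group.* The meridian of $D_1$ dies in $Q_0\times E(1)^\circ$. By 6.2(iv), the fundamental group of the complement of two fibers in $W_j$ is normally generated by either meridian. So the meridian of $D_2$ dies in $V$, and then so does that of $D_3$.

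Therefore $\pi_1V$ is the amalgam of the groups $\pi_1V_i$ over the groups $\pi_1D_i=\mathbb Z^4$. We have $\pi_1V_1=\pi_1V_2=\mathbb Z^4$. The piece $V_0$ kills the two $y$-circles, and $V_3$ kills the two $x$-circles. So $V$ is simply connected, and $V\to X\times Z$ is a homotopy equivalence by Whitehead's theorem.

The symplectic class restricts to $f_t^*a$ on $F$, and $f_t^*$ is injective. This proves the last assertion. ∎

**7.2. Corollary.** *Let $M^{2n}$ be a closed simply connected stably almost complex manifold with a class $a\in H^2(M;\mathbb Q)$ such that $a^n\ne0$. Then $M\times Z$ is homotopy equivalent to a closed symplectic manifold.* ∎

**7.3. Corollary.** *Let $X$ be a simply connected space whose rational cohomology is a Poincaré duality algebra of dimension $2n$, with $a^n\ne0$ for some class $a$ of degree 2. Then $X\times S^2\times Z$ has the rational homotopy type of a closed simply connected symplectic manifold. If $n$ is odd, so does $X\times Z$.*

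*Proof.* Multiplying by $S^2$ either before or after the construction, we may assume that $n$ is odd. The case $n=1$ is clear. In dimensions $4k+2\ge6$, every simply connected rational Poincaré space is rationally equivalent to a closed simply connected stably almost complex manifold. This is Sullivan's realization theorem in the form of [Mi2], with zero rational Chern classes. Now apply 7.2. ∎

**7.4. Remarks.** 1. The factor in 7.1 cannot be omitted. The manifold $\mathbb CP^2\#\mathbb CP^2$ is formally symplectic. With either orientation it violates the congruence $\chi+\sigma\equiv0\pmod4$, which holds for almost complex 4-manifolds. See [Mi1] for this obstruction in all dimensions $4k$.

2. Each knot surgery adds $\zeta$ to the tangent bundle and so changes the Pontryagin classes. For this reason the proof of 7.2 gives a homotopy equivalence and not a diffeomorphism.
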